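\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Scattering at every energy]{Scattering at every energy for the planar Klein--Gordon equation with exponential nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation $u_{tt}-\Delta u+ue^{u^2}=0$ on $\R^{1+2}$ has the critical growth of the Trudinger--Moser inequality. Struwe proved that its smooth solutions are global. Scattering was known when the energy is at most $2\pi$ and the cubic term is removed. We prove that every finite energy solution is global and scatters, with or without the cubic term, and that the wave operators are homeomorphisms of the energy space. No smallness, symmetry, decay or additional regularity is assumed. We use a rescaling that resembles the method by which Lam, Lu and Zhang reduce critical Trudinger--Moser inequalities to subcritical ones through dilations. This rescaling yields an inequality for outgoing waves with an arbitrarily large exponent (Theorem 1.1), from which it follows that outgoing data scatter (Theorem 1.2). Applying this fact near the vertex of a light cone gives global existence (Theorem 1.3), and applying it far from the vertex gives scattering (Theorem 1.4).
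\end{abstract}

\maketitle

\section{Introduction}

This introduction has three parts. Subsection 1.1 recalls the planar Trudinger--Moser inequalities and the dilation argument that links them. Subsection 1.2 describes what is known about the associated Klein--Gordon equation. The new results are stated in Subsection 1.3. All functions are real valued.

\subsection{Trudinger--Moser inequalities and dilations}

Trudinger \cite{T} and Moser \cite{Mo} showed that functions in $H^1_0$ of a bounded planar domain are square exponentially integrable, the sharp exponent being $4\pi$. On the whole plane, Adachi and Tanaka \cite{AT} found the following scale invariant version.

\medskip
\noindent\textbf{Theorem A.} \textit{For $0<\alpha<4\pi$,}
\[
AT(\alpha)=\sup_{v\in H^1(\R^2),\ 0<\|\nabla v\|_2\le1}\ \frac1{\|v\|_2^2}\int_{\R^2}\big(e^{\alpha v^2}-1\big)\,dx<\infty .
\]

Ruf \cite{R} proved that $\alpha=4\pi$ is allowed when the full $H^1$ norm is at most one. Lam, Lu and Zhang \cite{LLZ} related the two statements exactly. In the plane their identity is the following.

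\medskip
\noindent\textbf{Theorem B.} \textit{One has}
\[
\sup_{\|\nabla v\|_2^2+\|v\|_2^2\le1}\int_{\R^2}\big(e^{4\pi v^2}-1\big)\,dx=\sup_{0<\alpha<4\pi}\frac{4\pi-\alpha}{\alpha}\,AT(\alpha).
\]

The proof replaces $v$ by $v(\lambda x)/\theta$. The two parts of the norm respond differently to this substitution, while the integral transforms in a known way. Choosing the parameters according to the sizes of the two parts turns the critical problem into a subcritical one. We shall use a similar rescaling, with the radial and the angular derivative as the two parts.

\subsection{The Klein--Gordon equation with exponential nonlinearity}

Consider
\begin{equation}\label{KG}
u_{tt}-\Delta u+u+f(u)=0,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
Put $F(u)=\int_0^uf$, $V(u)=\frac12u^2+F(u)$, $\vec u=(u,u_t)$ and $\cH=H^1\times L^2$. The energy is
\[
E=\int_{\R^2}e\,dx,\qquad e=\tfrac12\big(u_t^2+|\nabla u|^2\big)+V(u).
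\]
A \emph{solution} on an interval $I$ is a distributional solution with $\vec u\in C(I;\cH)$. It \emph{scatters} if there are solutions $v_\pm$ of $v_{tt}-\Delta v+v=0$ such that $\|\vec u(t)-\vec v_\pm(t)\|_{\cH}\to0$ as $t\to\pm\infty$. The two model nonlinearities are
\[
f_1(u)=u\big(e^{u^2}-1\big),\qquad f_2(u)=u\big(e^{u^2}-1-u^2\big).
\]

Nakanishi \cite{N} proved scattering for defocusing powers higher than three. For $f_1$ and $f_2$ the Trudinger--Moser inequality singles out the level $E=2\pi$, and larger energies are called supercritical. The next theorem combines results of Ibrahim, Majdoub and Masmoudi \cite{IMM1} and of the same authors with Nakanishi \cite{IMMN}.

\medskip
\noindent\textbf{Theorem C.} \textit{Let $E\le2\pi$. If $f=f_1$, the solution is global. If $f=f_2$, it is global and scatters.}
\medskip

A different treatment of radial data is given in \cite{GS}. For $E>2\pi$ the flow is not uniformly continuous on bounded sets \cite{IMM2}. In spite of this, Struwe \cite{S} proved the following.

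\medskip
\noindent\textbf{Theorem D.} \textit{If $f=f_1$, smooth data of any size give a global smooth solution.}
\medskip

Theorem D says nothing about large times. Sack and Struwe \cite{SS} obtained scattering for the \emph{massless} equation with nonlinearity $f_2$ and smooth compactly supported data. They use conformal inversion, which is not a symmetry of the Klein--Gordon operator. To our knowledge, scattering for \eqref{KG} with $E>2\pi$ has remained open, even for smooth compactly supported data.

The cubic term of $f_1$ is a separate difficulty, because it is critical for scattering. The purely cubic equation was treated by Killip, Stovall and Visan \cite{KSV}, using Dodson's theorem \cite{D} on the cubic Schr\"odinger equation.

\medskip
\noindent\textbf{Theorem E.} \textit{Let $\sigma\ge0$. If $\|\vec w(0)\|_{\cH}\le M$, the solution of}
\begin{equation}\label{cubic}
w_{tt}-\Delta w+w+\sigma w^3=0
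\end{equation}
\textit{is global, and $\|w\|_{L^4(\R\times\R^2)}\le C(M,\sigma)$.}

\subsection{Main results}

A wave that left the origin at time zero has velocity close to $x/t$, so the Lorentz derivative $t\nabla v+xv_t$ is small compared with $t$. Our first result says that such waves are not subject to the threshold $4\pi$.

\begin{theorem}\label{TM}
There are absolute constants $c,C>0$ with the following property. Let $t>0$ and $0<\eta\le1$, and let $v\in H^1(\R^2)$ and $h\in L^2(\R^2)$ satisfy
\begin{equation}\label{TMhyp}
\|\nabla v\|_2\le1,\qquad \|h\|_2\le1,\qquad \|v\|_2+\|t\nabla v+xh\|_2\le\eta t .
\end{equation}
Then
\[
\int_{\R^2}\big(e^{\alpha v^2}-1\big)\,dx\le C\alpha\|v\|_2^2\qquad\text{for }0<\alpha\le c/\eta .
\]
The order $1/\eta$ is optimal: no such bound holds for $\alpha>4\pi/\eta$.
\end{theorem}

From now on we assume that $f\in C^1(\R)$ and that, for some $\sigma\ge0$ and $C_0,\kappa>0$,
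\begin{gather}
f(u)=\sigma u^3+g(u),\qquad g(0)=0,\qquad |g'(u)|\le C_0u^4e^{\kappa u^2},\label{H1}\\
uf(u)\ge4F(u)\ge0,\qquad \lim_{|u|\to\infty}\frac{uf(u)}{F(u)}=\infty .\label{H2}
\end{gather}
These conditions hold for $f_1$, for $f_2$ and for $\sinh u-u$.

Let $\cH^-=L^2\times H^{-1}$. For $s>0$ and compactly supported $\phi=(\phi_0,\phi_1)\in\cH$, define
\begin{align*}
\Gamma_s\phi&=\big(s\nabla\phi_0+x\phi_1,\ \nabla\phi_0+s\nabla\phi_1+x(\Delta\phi_0-\phi_0-\sigma\phi_0^3)\big),\\
d_s(\phi)&=s^{-1}\big(\|\phi\|_{\cH^-}+\|\Gamma_s\phi\|_{\cH^-}\big).
\end{align*}
If $w$ solves \eqref{cubic} and $\vec w(s)=\phi$, then $\Gamma_s\phi$ is the pair of Cauchy data of $t\nabla w+xw_t$ at time $s$. We regard $\phi$ as outgoing when $d_s(\phi)$ is small.

\begin{theorem}\label{out}
For every $M$ there are $\eta,K>0$, independent of $s>0$, with the following property. Let $\phi$ be compactly supported, and suppose that
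\[
\|\phi\|_{\cH}\le M,\qquad d_s(\phi)\le\eta,\qquad \|\vec u(s)-\phi\|_{\cH}\le\eta .
\]
Then the solution $u$ of \eqref{KG} exists on $[s,\infty)$, and $\|f(u)\|_{L^1([s,\infty);L^2)}\le K$.
\end{theorem}

Letting $s\to0$, we extend Theorem D to the energy space.

\begin{theorem}\label{global}
For all data in $\cH$, equation \eqref{KG} has a unique solution on $\R$. The energy is conserved, and the solution map is locally Lipschitz from $\cH$ to $C([-T,T];\cH)$ for every $T$.
\end{theorem}

Letting $s\to\infty$, we obtain the principal result.

\begin{theorem}\label{scat}
Every solution of \eqref{KG} satisfies $f(u)\in L^1(\R;L^2)$ and scatters. The maps $\vec u(0)\mapsto\vec v_\pm(0)$ are homeomorphisms of $\cH$ onto itself.
\end{theorem}

We do not claim that $\|f(u)\|_{L^1L^2}$ is bounded by a function of the energy alone.

Of the theorems quoted above, the proofs use only A and E. Several other ingredients have earlier sources. Struwe \cite{S} already improved the Trudinger--Moser exponent when one directional derivative is small; see also the affine inequality in \cite{CLYZ}. Lemma \ref{tip} uses the dilation multiplier, as in \cite{ShS}, together with Struwe's device of subtracting a circular mean. Lemma \ref{mor} is a form of Nakanishi's Morawetz estimate \cite{N}. Commuting with Lorentz derivatives is Klainerman's method \cite{K}. Smallness of a linear evolution in an Orlicz norm is used to control the nonlinear one in \cite{BMM,BIP}. What is new is Theorems \ref{TM} and \ref{out} and their application at both ends of the cone, which replaces the induction on energy of \cite{N,IMMN}.

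\section{Some lemmata}

We use polar coordinates $(r,\theta)$, and write $B_R=\{|x|<R\}$ and $\Box=\partial_t^2-\Delta$. Constants $C$ depend at most on $f$. Theorem A with $\alpha=2\pi$ gives
\begin{equation}\label{AT}
\int\big(e^{\beta z^2}-1\big)\,dx\le C\beta\|z\|_2^2\qquad\text{if }\beta\|\nabla z\|_2^2\le2\pi .
\end{equation}

\begin{lemma}\label{dil}
Let $z\in H^1(\R^2)$ have compact support disjoint from a closed ray issuing from the origin. Suppose that $\|z_r\|_2\le a$ and $\|r^{-1}z_\theta\|_2\le b$, where $0<b\le a$. Then the inequality in \eqref{AT} holds for $0<\beta\le\pi/(ab)$.
\end{lemma}

\begin{proof}
We may take the ray to be $\theta=0$. Put $\lambda=\sqrt{b/a}\le1$ and
\[
\tilde z(r,\theta)=z(\lambda r,\theta/\lambda^2)\qquad\text{for }0<\theta<2\pi\lambda^2,
\]
with $\tilde z=0$ elsewhere. This change of variables preserves $r\,dr\,d\theta$. Hence $\tilde z\in H^1$ is equimeasurable with $z$, and
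\[
\|\nabla\tilde z\|_2^2=\lambda^2\|z_r\|_2^2+\lambda^{-2}\|r^{-1}z_\theta\|_2^2\le2ab .
\]
Now apply \eqref{AT} to $\tilde z$.
\end{proof}

We measure exponential integrability by the norm
\[
\|v\|_*=\sup_{m=2,3,\dots}(2m)^{-1/2}\|v\|_{2m}.
\]
Since $y^m\le m!\,(e^y-1)$ for $y\ge0$, \eqref{AT} gives $\|v\|_*\le C\|v\|_{H^1}$.

\begin{lemma}\label{nl}
There is $\varepsilon_0>0$ such that the following hold for $0<\varepsilon\le\varepsilon_0$ and $v,\tilde v\in H^1$.
\begin{enumerate}
\item[(a)] If $\|v\|_*,\|\tilde v\|_*\le\varepsilon$, then
\[
\|g(v)-g(\tilde v)\|_2\le C\varepsilon^2\big(\|v\|_{12}+\|\tilde v\|_{12}\big)^2\|v-\tilde v\|_{12}.
\]
\item[(b)] If $R\ge1$ and $\|v\|_{H^1(|x|>R)}\le\varepsilon$, then $\|f(v)\|_{L^2(|x|>R)}\le C\varepsilon^3$.
\item[(c)] $\|f(v)\|_{H^{-1}}\le\varepsilon^{-1}\int vf(v)\,dx+C\varepsilon^3$.
\item[(d)] The map $f:H^1\to L^2$ is Lipschitz near every point.
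\end{enumerate}
\end{lemma}

\begin{proof}
(a) For small $\varepsilon_0$,
\[
\int v^8e^{4\kappa v^2}dx\le\varepsilon^8\sum_{m\ge0}\frac{(4\kappa\varepsilon^2)^m}{m!}(2m+8)^{m+4}\le C\varepsilon^8 .
\]
Thus $\|v^2e^{\kappa v^2}\|_4\le C\varepsilon^2$, and likewise for $\tilde v$. Use \eqref{H1} and H\"older's inequality.

(b) Extend $v$ from $\{|x|>R\}$ to the plane with $H^1$ norm at most $C\varepsilon$, which is possible uniformly in $R\ge1$. After decreasing $\varepsilon_0$, apply (a) and Sobolev's inequality to the extension.

(c) Let $\|h\|_{H^1}\le1$. Where $|v|\ge\varepsilon|h|$ we have $|f(v)h|\le\varepsilon^{-1}vf(v)$. Elsewhere the bound $|f(v)|\le C|v|^3e^{(\kappa+1)v^2}$ gives $|f(v)h|\le C\varepsilon^3(e^{2\pi h^2}-1)$. Integrate and use \eqref{AT}.

(d) Let $\beta=4\kappa+1$. Near a given point of $H^1$, write $v=v_1+v_2$ with $v_1\in C_c^\infty$ fixed and $v_2$ small in $H^1$. Since
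\[
e^{\beta v^2}-1\le\big(e^{4\beta v_1^2}-1\big)+\big(e^{4\beta v_2^2}-1\big),
\]
the integral of $e^{\beta v^2}-1$ is bounded near that point. Also $|f'(y)|^4\le C(e^{\beta y^2}-1)$. Hence $f(v)-f(\tilde v)=p\,(v-\tilde v)$ with $p$ bounded in $L^4$.
\end{proof}

By (d) and Duhamel's formula, all data in $\cH$ have a unique maximal solution, with locally Lipschitz dependence on compact time intervals; compare \cite{IMM2}. If $f(u)\in L^1_tL^2_x$ up to an endpoint of the lifespan, Duhamel's integral converges in $\cH$. Then that endpoint is infinite, and $u$ scatters there.

Two solutions whose data agree on $B_R$ at time $s$ agree for $|x|<R-|t-s|$. Indeed, their difference solves $(\Box+1+p)z=0$ with $p\in L^\infty_tL^4_x$ on compact time intervals, so the local energy estimate, the embedding $H^1\subset L^4$ on balls and Gronwall's lemma apply.

For an interval $I$, put
\[
\|z\|_{S(I)}=\|z\|_{L^3(I;L^6)}+\|z\|_{L^3(I;L^{12})},\qquad
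\|z\|_{X(I)}=\|\vec z\|_{L^\infty(I;\cH)}+\|z\|_{S(I)}.
\]
The Strichartz estimates (see \cite{KSV}) state that, for $s\in I$, $2<q\le\infty$ and $\frac1q+\frac1\rho=\frac12$,
\begin{equation}\label{str}
\|z\|_{L^q(I;W^{1-2/q,\rho})}\le C_q\big(\|\vec z(s)\|_{\cH}+\|(\Box+1)z\|_{L^1(I;L^2)}\big).
\end{equation}
Since $W^{1/3,6}\subset L^6\cap L^{12}$, the right side also controls $\|z\|_{X(I)}$.

\begin{lemma}\label{lin}
Let $w$ solve \eqref{cubic} with $\|\vec w(s)\|_{\cH}\le M$, and let $p=\sigma w^2$ or $p=3\sigma w^2$. There is $K=K(M)$ such that $\|w\|_{X(\R)}\le K$, and such that every finite energy solution of $(\Box+1+p)z=k$ on an interval $I\ni t_0$ satisfies
\begin{equation}\label{lin1}
\|z\|_{X(I)}\le K\big(\|\vec z(t_0)\|_{\cH}+\|k\|_{L^1(I;L^2)}\big).
\end{equation}
If $k=0$, then also
\begin{equation}\label{lin2}
\|\vec z(t)\|_{\cH^-}\le K\|\vec z(t_0)\|_{\cH^-},\qquad t\in I .
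\end{equation}
\end{lemma}

\begin{proof}
Energy conservation bounds $\vec w$ in $\cH$. By Theorem E, $\R$ is a union of $C(M,\delta)$ intervals on which $\|w\|_{L^4_{t,x}}\le\delta$. On each of them
\[
\|w^3\|_{L^1L^2}\le\delta^{3/2}\|w\|_{L^{12/5}L^{12}}^{3/2}.
\]
For small $\delta=\delta(M)$, \eqref{str} and a continuity argument give $\|w\|_{X(\R)}\le K$.

Next, $\|pz\|_{L^1L^2}\le3\sigma\|w\|_S^2\|z\|_S$. Splitting $I$ into a bounded number of intervals on which $\|w\|_S$ is small, we obtain solvability of the Cauchy problem and \eqref{lin1}.

Finally, if $z$ and $y$ solve the homogeneous equation, then $\int(zy_t-z_ty)\,dx$ is constant in time. Take the supremum over $\|\vec y(t)\|_{\cH}\le1$ and apply \eqref{lin1} to $y$. This gives \eqref{lin2}.
\end{proof}

The last two lemmata concern light cones. Let $A$ be a constant, $U=u-A$ and $\ell=\frac12(u_t^2-|\nabla u|^2)-V(u)$. A $C^2$ solution of \eqref{KG} satisfies
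\begin{align}
\partial_te-\dv(u_t\nabla u)&=0,\label{I1}\\
\partial_t(u_t\,x\cdot\nabla u)-\dv\big((x\cdot\nabla u)\nabla u+x\ell\big)&=2V(u)-u_t^2,\label{I2}\\
\partial_t(Uu_t)-\dv(U\nabla u)&=u_t^2-|\nabla u|^2-UV'(u).\label{I3}
\end{align}
A law $\partial_tP-\dv J=G$ gives
\[
\frac{d}{dt}\int_{B_t}P=\int_{\partial B_t}\Big(P+J\cdot\frac xr\Big)+\int_{B_t}G .
\]
With $\partial_+=\partial_t+\partial_r$, the boundary integrands for \eqref{I1}, \eqref{I2} and \eqref{I3} are, respectively,
\begin{equation}\label{bd}
\Phi=\tfrac12(\partial_+u)^2+\tfrac12r^{-2}u_\theta^2+V(u),\qquad
t\big((\partial_+u)^2-\Phi\big),\qquad U\partial_+u .
\end{equation}
In particular, $E(t)=\int_{B_t}e(t)\,dx$ satisfies $E'(t)=\int_{\partial B_t}\Phi\ge0$. The total energy $E$ is conserved, and by translation and time reversal
\begin{equation}\label{mono}
\int_{B_R}e(s)\,dx\le\int_{B_{R+|t-s|}}e(t)\,dx .
\end{equation}

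We shall compute as if $u$ were $C^2$. To justify this, mollify $u$ in $x$. The result is $C^2$, and by Lemma \ref{nl}(d) it solves \eqref{KG} up to an error that tends to zero in $L^1_tL^2_x$ on compact time intervals. In each conclusion below, integrals of $\Phi$ have been replaced by differences of $E(t)$. All remaining terms, including traces on circles, converge when $\vec u$ converges in $C_t\cH$.

\begin{lemma}\label{tip}
Let $u$ be a solution on $(0,t_0]$, and put
\[
Q(t,A)=\int_{B_t}\Big[\Big(u_t+\frac rtu_r\Big)^2+\Big(1-\frac{r^2}{t^2}\Big)u_r^2+\frac{u_\theta^2}{r^2}+\frac{(u-A)^2}{t^2}\Big]dx .
\]
There are $t_n\downarrow0$ and $A_n\in\R$ such that $Q(t_n,A_n)\to0$.
\end{lemma}

\begin{proof}
Let $E_0=\lim_{t\downarrow0}E(t)$. For fixed $A$, define
\[
I(t)=\int_{B_t}\big(te+u_t\,x\cdot\nabla u+\tfrac12Uu_t\big)dx,\qquad m_A(t)=\frac1t\int_{\partial B_t}U^2 .
\]
By \eqref{I1}--\eqref{bd},
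\[
I'(t)=t\int_{\partial B_t}(\partial_+u)^2+\frac t4m_A'(t)+\int_{B_t}\big(3V(u)-\tfrac12UV'(u)\big)dx .
\]
By \eqref{H2} there is $u_*$ such that $uV'(u)\ge12V(u)$ for $|u|\ge u_*$. The last integrand is therefore nonpositive when $|u|\ge\max(u_*,2|A|)$. Otherwise it is at most $Ce^{CA^2}$, by \eqref{H1}. Moreover $tm_A'\le(tm_A)'$, and $I(s)\to0$ as $s\to0$ because $\vec u$ is bounded in $\cH$. Integrating over $[s,t]$ and letting $s\to0$, we get
\[
I(t)\le2t\big(E(t)-E_0\big)+\frac t4m_A(t)+Ct^3e^{CA^2}.
\]
On the other hand, with $Z=u_t+ru_r/t$, an integration by parts gives
\begin{align*}
I(t)&=\int_{B_t}\Big[\frac t2\Big(Z^2+\Big(1-\frac{r^2}{t^2}\Big)u_r^2+\frac{u_\theta^2}{r^2}\Big)+tV(u)+\frac{UZ}2+\frac{U^2}{2t}\Big]dx-\frac t4m_A(t)\\
&\ge\frac t4Q(t,A)-\frac t4m_A(t).
\end{align*}
Hence, for all $t$ and $A$,
\begin{equation}\label{Q}
Q(t,A)\le8\big(E(t)-E_0\big)+2m_A(t)+Ct^2e^{CA^2}.
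\end{equation}

Let $A(t)$ be the mean of $u(t)$ on $\partial B_t$. Then $|A'(t)|^2\le E'(t)/(\pi t)$, so
\[
|A(t)-A(t_1)|^2\le\frac1\pi\big(E(t_1)-E_0\big)\log\frac{t_1}t,\qquad0<t<t_1 .
\]
As $t_1$ is arbitrary, $A(t)^2=o(\log(1/t))$. Thus the last term of \eqref{Q} tends to zero when $A=A(t)$. Poincar\'e's inequality on the circle gives $m_{A(t)}(t)\le2tE'(t)$, whence $\int_0^{t_0}m_{A(t)}(t)\,dt/t<\infty$. Choose $t_n\downarrow0$ with $m_{A(t_n)}(t_n)\to0$, and put $A_n=A(t_n)$.
\end{proof}

\begin{lemma}\label{mor}
Every solution on $[1,\infty)$ satisfies
\[
\int_1^\infty\frac{dt}t\int_{B_t}\Big(\Big|\nabla u+\frac xtu_t\Big|^2+uf(u)\Big)dx\le CE .
\]
\end{lemma}

\begin{proof}
Put $a=|x|^2/(2t^2)$ and $q=(1-a)/t$. Multiply \eqref{I1} by $a$, \eqref{I2} by $1/t$, and \eqref{I3} with $A=0$ by $q$, and add. We obtain a law with
\begin{align*}
P&=ae+u_t\,\frac xt\cdot\nabla u+quu_t,\\
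G&=-\frac1t\Big|\nabla u+\frac xtu_t\Big|^2-q\big(uf(u)-2F(u)\big)+u\big(q_tu_t-\nabla q\cdot\nabla u\big).
\end{align*}
On $B_t$ with $t\ge1$ we have $|P|\le Ce$ and $q\ge1/(2t)$, and the last term of $G$ is $O(t^{-2}e)$. Also $uf-2F\ge uf/2$. By \eqref{bd} and $V\ge u^2/2$, the boundary integrand is $O(\Phi)$. Integration in time proves the lemma.
\end{proof}

\section{A Trudinger--Moser inequality for outgoing waves and the evolution of outgoing data}

We first prove Theorem \ref{TM}. The dilation of Lemma \ref{dil} is chosen separately on each dyadic annulus, and the factor $\|z\|_2^2$ in the subcritical inequality allows us to add the results. We then deduce Theorem \ref{out}.

\begin{proof}[Proof of Theorem \ref{TM}]
Taking angular and radial components in \eqref{TMhyp}, we find
\begin{equation}\label{comp}
\|r^{-1}v_\theta\|_2\le\eta,\qquad \|v_r\|_{L^2(B_{\delta t})}\le\min(1,\eta+\delta)\quad(\delta>0).
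\end{equation}
Put $\delta_j=2^j\sqrt\eta$. Choose a nonnegative partition of unity $1=\chi_0+\sum_{j\ge1}(\chi_j^++\chi_j^-)$ as follows. The function $\chi_0$ is supported in $\{r\le2\delta_0t\}$. Each $\chi_j^\pm$ is supported in $\{\delta_jt/2\le r\le2\delta_jt\}$ and vanishes near a ray. A function with index $j$ has gradient at most $C/(\delta_jt)$, and at most four of the functions are nonzero at any point.

By \eqref{comp} and $\|v\|_2\le\eta t$, we have $\|\nabla(\chi_0v)\|_2\le C\sqrt\eta$. For $z=\chi_j^\pm v$ and $\mu_j=\min(1,\delta_j)\ge\sqrt\eta$, we have in the same way
\[
\|z_r\|_2\le C_1\mu_j=:a,\qquad \|r^{-1}z_\theta\|_2\le C_1\eta/\mu_j=:b .
\]
Here $b\le a$ and $ab=C_1^2\eta$. Let $\alpha\le c/\eta$ with $c$ small. By \eqref{AT} and Lemma \ref{dil}, every piece $z$ of $v$ satisfies
\[
\int\big(e^{16\alpha z^2}-1\big)dx\le C\alpha\|z\|_2^2 .
\]
Since $|v|\le4\max|z|$ and $\sum z^2\le v^2$ pointwise, summing over the pieces proves the inequality.

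For optimality, let $m\in H^1_0(B_1)$ be radial with $\|\nabla m\|_2=1$, and put
\[
t=8/\eta,\qquad v(x)=\sqrt\eta\;m\big((x_1-t)/\eta,\,x_2\big),\qquad h=-\partial_1v .
\]
Then $\|\partial_1v\|_2^2=\frac12$, $\|\partial_2v\|_2^2=\frac12\eta^2$, $\|v\|_2\le1$ and $\|t\nabla v+xh\|_2\le8/\sqrt2+1$. So \eqref{TMhyp} holds. But
\[
\int\big(e^{\alpha v^2}-1\big)dx=\eta\int\big(e^{\alpha\eta m^2}-1\big)dx,
\]
which is unbounded along Moser's sequence \cite{Mo} if $\alpha\eta>4\pi$.
\end{proof}

Taking $\alpha=c/\eta$ gives $\|v\|_{2m}^{2m}\le Cm!\,(\eta/c)^{m-1}\|v\|_2^2$. Hence
\begin{equation}\label{star}
\|v\|_*\le C\eta^{1/4}\qquad\text{if \eqref{TMhyp} holds and }\|v\|_2\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{out}]
Below, $K$ denotes constants that depend only on $M$ and $f$. The functional $d_s$ is continuous on the elements of $\cH$ supported in a fixed ball. Mollifying $\phi$ and doubling $\eta$, we may therefore assume $\phi\in C_c^\infty\times C_c^\infty$.

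Let $w$ solve \eqref{cubic} with $\vec w(s)=\phi$. It is smooth and has compact support at each time. The fields $L_j=t\partial_j+x_j\partial_t$ commute with $\Box$, so
\[
(\Box+1+\sigma w^2)w=0,\qquad(\Box+1+3\sigma w^2)L_jw=0 .
\]
By Lemma \ref{lin}, $\|w\|_{X(\R)}\le K$ and
\[
\|w(t)\|_2+\|t\nabla w+xw_t\|_2\le Ks\,d_s(\phi)\le K\eta t,\qquad t\ge s .
\]
Applying \eqref{star} to $v=w(t)/K$ and $h=w_t(t)/K$, we obtain
\begin{equation}\label{wsmall}
\sup_{t\ge s}\|w(t)\|_*\le K\eta^{1/4}.
\end{equation}

The difference $z=u-w$ solves
\[
(\Box+1+3\sigma w^2)z=-\sigma(3wz^2+z^3)-g(u).
\]
The function $y(T)=\|z\|_{X([s,T])}$ is continuous on the forward lifespan of $u$, and $y(s)\le\eta$. Suppose that $y(T)\le\eta^{1/4}$. Then $\|u\|_{S([s,T])}\le K$, and \eqref{wsmall} gives $\|u(t)\|_*\le K\eta^{1/4}\le\varepsilon_0$ on $[s,T]$. By Lemma \ref{nl}(a) and \eqref{lin1},
\[
y(T)\le K\big(\eta+y(T)^2+y(T)^3+\eta^{1/2}\big)\le\tfrac12\eta^{1/4},
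\]
provided that $\eta$ is small in terms of $M$. By continuity, $y\le\eta^{1/4}$ on the whole forward lifespan. Hence $\|f(u)\|_{L^1L^2}\le K$ there, and that lifespan is $[s,\infty)$.
\end{proof}

\section{Global existence and asymptotic behavior at arbitrary energy}

We now show that every solution is nearly outgoing at suitable times, first near the vertex of a cone and then far from it. Fix a radial $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$.

\subsection{Global existence in the energy space}

\begin{proof}[Proof of Theorem \ref{global}]
By time translation and reversal, it suffices to show that every solution on $(0,t_0]$ satisfies $f(u)\in L^1((0,t_0);L^2)$. By \eqref{mono}, energy conservation and Lemma \ref{nl}(b), $f(u(t))$ is bounded in $L^2(|x|>R)$ for some $R$. By compactness and spatial translation, it remains to find $\rho>0$ such that
\begin{equation}\label{goal}
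f(u)\in L^1\big((0,\rho);L^2(B_\rho)\big).
\end{equation}

\emph{Step 1: there is little energy just outside the cone.} Let $\varepsilon>0$. Choose $t_1\le t_0$ with $E(t_1)<E_0+\varepsilon^2$, and then $0<r_0<t_1$ with $\int_{B_{t_1+r_0}}e(t_1)<E_0+\varepsilon^2$. By \eqref{mono} and $E(t)\ge E_0$,
\begin{equation}\label{ext}
\int_{t<|x|<r_0}e(t)\,dx\le\varepsilon^2,\qquad0<t<r_0 .
\end{equation}
This remains true when $r_0$ is decreased. In particular, $\int_{t<|x|<2t}e(t)\to0$ as $t\to0$.

\emph{Step 2: the interior part is outgoing.} Take $t_n$ and $A_n$ from Lemma \ref{tip}. We write $s=t_n$, and all limits are taken as $n\to\infty$. The functions $y\mapsto u(s,sy)-A_n$ tend to zero in $L^2(B_1)$. Their gradients are bounded in $L^2(B_2)$ and tend to zero in $L^2(B_2\setminus B_1)$. By Poincar\'e's inequality and Rellich's theorem, they tend to zero in $L^2(B_2)$. Define
\[
\phi_0=\zeta(x/s)\big(u(s)-A_n\big),\qquad\phi_1=-s^{-1}\dv(x\phi_0).
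\]
Then $\phi$ is supported in $B_{2s}$, and
\begin{equation}\label{phi}
s^{-1}\|\phi_0\|_2+\|\nabla\phi_0\|_{L^2(|x|>s)}+\|r^{-1}\partial_\theta\phi_0\|_2+\big\|(1-r^2/s^2)\partial_r\phi_0\big\|_2\to0 .
\end{equation}
Also $\|\phi\|_{\cH}\le M$, where $M$ is independent of $n$ and $\varepsilon$.

We claim that $d_s(\phi)\to0$. First, $\|\phi\|_{\cH^-}\le C\|\phi_0\|_2=o(s)$. Second,
\[
s\nabla\phi_0+x\phi_1=s\Big(\nabla\phi_0-\frac xs\Big(\frac xs\cdot\nabla\phi_0\Big)\Big)-\frac{2x}s\phi_0
\]
is $o(s)$ in $L^2$ by \eqref{phi}. Third,
\[
\partial_j\phi_0+s\partial_j\phi_1+x_j\Delta\phi_0=-\partial_j\phi_0+\sum_k\partial_k\big(x_j\partial_k\phi_0-x_k\partial_j\phi_0\big)
\]
has $H^{-1}$ norm at most $\|\phi_0\|_2+\|\partial_\theta\phi_0\|_2=o(s)$. Finally $\|x(\phi_0+\sigma\phi_0^3)\|_2=o(s)$, since $\phi_0$ tends to zero in $L^2$ and is bounded in $H^1$. The claim follows.

\emph{Step 3: localization.} Since $\vec u$ is bounded in $\cH$, $u(t)$ converges in $L^2$ as $t\to0$ to some $u^*\in H^1$. Put
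\[
\chi(x)=\min\Big\{1,\Big(\frac{\log|x|}{\log r_0}-1\Big)_+\Big\}.
\]
For $r_0<\frac12$, this function equals one on $B_{r_0^2}$, vanishes outside $B_{r_0}$, and satisfies $|\nabla\chi|\le2/(r|\log r|)$. By the planar Hardy inequality, $u^*/(r\log r)\in L^2(B_{1/2})$. So we may decrease $r_0$ until $\|u^*\nabla\chi\|_2\le\varepsilon$. Then $\|u(s)\nabla\chi\|_2\le\varepsilon+o(1)$.

For large $n$ we have, on $B_s$,
\[
\nabla(\chi u-\phi_0)=0,\qquad\chi u_t-\phi_1=u_t+\frac rsu_r+\frac{2\phi_0}s .
\]
The last expression tends to zero in $L^2(B_s)$ by Lemma \ref{tip}. So do $u(s)$ and $\phi_0$. Outside $B_s$ we use \eqref{ext} and \eqref{phi}. Altogether,
\[
\|\chi\vec u(s)-\phi\|_{\cH}\le C\varepsilon+o(1).
\]

Choose $\varepsilon$ so small that Theorem \ref{out} applies for all large $n$. The solution $u_n$ with data $\chi\vec u(t_n)$ at time $t_n$ then satisfies $\|f(u_n)\|_{L^1([t_n,\infty);L^2)}\le K(M)$. By finite speed of propagation, $u_n=u$ on $(t_n,\rho)\times B_\rho$, where $\rho=r_0^2/2$. Letting $n\to\infty$ gives \eqref{goal}.
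\end{proof}

\subsection{Scattering and the wave operators}

Lemma \ref{mor} controls the first component of $\Gamma_s$ at suitable times. The second component will be recovered by an equipartition identity.

\begin{proof}[Proof of Theorem \ref{scat}]
By time reversal we need only consider $t\to+\infty$. Constants $K$ may now depend on $E$, but not on the small parameter $\varepsilon\le\varepsilon_0$.

\emph{Step 1: choice of a time interval.} Choose $R\ge1$ such that the initial energy outside $B_R$ is at most $\varepsilon^2/2$. Translate time so that the initial time is $R$. By \eqref{mono},
\begin{equation}\label{ext2}
\int_{|x|>t}e(t)\,dx\le\varepsilon^2/2,\qquad t\ge R .
\end{equation}
Since $\sum1/n$ diverges, Lemma \ref{mor} provides a sequence of integers $n\to\infty$ along which, with $I=[n,n+1]$,
\[
\int_I\int_{B_t}\Big(\Big|\nabla u+\frac xtu_t\Big|^2+uf(u)\Big)dx\,dt\to0 .
\]
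Put
\[
b(x)=\frac xn\,\zeta\Big(\frac x{4n}\Big),\qquad W=\nabla u+bu_t,\qquad Y=\nabla u_t+b(\Delta-1)u .
\]
Then $|\nabla^jb|\le Cn^{-j}$ for $j=0,1,2$, and $\|W\|_2+\|Y\|_{H^{-1}}\le K$. For $t\in I$ we have $|b-x/t|\le1/n$ on $B_t$. By \eqref{ext2} and parts (b) and (c) of Lemma \ref{nl},
\begin{equation}\label{avg}
\int_I\Big(\|W\|_2+\int uf(u)\,dx+\|f(u)\|_{H^{-1}}\Big)dt\le K\varepsilon+o(1).
\end{equation}

\emph{Step 2: equipartition.} Equation \eqref{KG} gives
\[
W_t=Y-bf(u),\qquad Y_t=(\Delta-1)W+[b,\Delta]u_t-\nabla f(u),
\]
in $C_tH^{-1}$ and $C_tH^{-2}$ respectively. Here $\|[b,\Delta]u_t\|_{H^{-1}}\le K/n$. With $(\varphi,\psi)_{-1}=\langle\varphi,(1-\Delta)^{-1}\psi\rangle$, it follows that
\[
\frac d{dt}(W,Y)_{-1}=\|Y\|_{H^{-1}}^2-\|W\|_2^2+\mathcal E,\qquad|\mathcal E|\le K\big(\|f(u)\|_{H^{-1}}+n^{-1}\big).
\]
Multiply by $\omega(t-n)$, where $\omega\in C_c^\infty(0,1)$ is nonnegative with integral one, and integrate by parts. Since $|(W,Y)_{-1}|\le K\|W\|_2$, \eqref{avg} gives
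\[
\int_I\omega(t-n)\|Y\|_{H^{-1}}^2\,dt\le K\varepsilon+o(1).
\]
Hence there is $s\in I$ at which
\begin{equation}\label{good}
\|W\|_2+\|Y\|_{H^{-1}}^2+\int uf(u)\,dx\le K\varepsilon+o(1).
\end{equation}

\emph{Step 3: the solution is outgoing at time $s$.} Let $\zeta_n=\zeta(x/2n)$ and $\phi=\zeta_n\vec u(s)$. Then $\|\phi\|_{\cH}\le K$, and $\|\vec u(s)-\phi\|_{\cH}\le C\varepsilon$ by \eqref{ext2}. On the support of $\zeta_n$ we have $x=nb$, and $|s-n|\le1$. Therefore
\[
\big\|\Gamma_s\phi-\big(n\zeta_nW,\ n\zeta_nY-\sigma x\phi_0^3\big)\big\|_{\cH^-}\le K .
\]
By \eqref{H2}, $F(u)/u^4$ is nondecreasing in $|u|$ on each half line. Its limit at zero is $\sigma/4$, so $\sigma u^4\le uf(u)$. Since $L^{4/3}\subset H^{-1}$,
\[
\sigma\|x\phi_0^3\|_{H^{-1}}\le C\sigma n\|u(s)\|_4^3\le Cn\Big(\int uf(u)\,dx\Big)^{3/4}.
\]
Together with \eqref{good}, these bounds give $d_s(\phi)\le K\sqrt\varepsilon+o(1)$.

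Fix $\varepsilon$ small in terms of $E$, and then take $n$ large. Theorem \ref{out} yields $f(u)\in L^1([s,\infty);L^2)$. Thus $u$ scatters, and by \eqref{str}
\begin{equation}\label{tail}
\|u-v_+\|_{X([T,\infty))}\to0\qquad\text{as }T\to\infty .
\end{equation}

\emph{Step 4: the wave operators.} Let $v$ be any free solution of finite energy. Then $\|v(t)\|_*\to0$ as $t\to\infty$. For Schwartz data this follows from dispersive decay, and the general case follows by density. Fix a small $\delta>0$. For all large $T$,
\[
\|v\|_{S([T,\infty))}+\sup_{t\ge T}\|v(t)\|_*\le\delta .
\]
Let $\mathcal B$ be the closed ball of radius $\delta$ about $v$ in $X([T,\infty))$. By Lemma \ref{nl}(a), the map $f:\mathcal B\to L^1L^2$ is bounded by $C\delta^3$ and has Lipschitz constant at most $C\delta^2$. So Duhamel's equation, based either at $T$ or at $+\infty$, is a contraction on $\mathcal B$ whenever its free part is within $\delta/2$ of $v$. The fixed point is a Lipschitz function of the free part.

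The equation based at $+\infty$, together with Theorem \ref{global}, produces a global solution $u$ with $v_+=v$. This solution is unique, because by \eqref{tail} every such solution lies in $\mathcal B$ for large $T$. For large $T$ the two contractions also show that $\vec v_+(0)\mapsto\vec u(T)$ and its inverse are Lipschitz near the given points. Finally, $\vec u(0)\mapsto\vec u(T)$ is a homeomorphism of $\cH$ by Theorem \ref{global}. Hence so is $\vec u(0)\mapsto\vec v_+(0)$.
\end{proof}

\end{document}
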